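# Approximate Pattern Matching on Dynamic Strings in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe data structures that search for a pattern with up to $k$ errors while both the text and the pattern are being edited. The errors can be mismatches, wildcards, or edit operations. For constant $k$ and any integer alphabet, an update takes $\log^{k+O(1)}n$ amortized time. Within the same time we decide whether the pattern occurs anywhere in the text, and each occurrence is reported in polylogarithmic time. Previous solutions needed polynomial time per operation. Our bounds remain $n^{o(1)}$ for all $k=o(\log n)$; under the Strong Exponential Time Hypothesis this is impossible for $k=\Theta(\log n)$. For constant $k$ and a constant size alphabet we also obtain polylogarithmic bounds in $O(n)$ words of space.

## 1 Introduction

In the approximate indexing problem we store a text $T$ so that the fragments of $T$ within distance $k$ of a pattern $P$ can be found quickly. The distance is either the Hamming distance or the edit distance. In this paper we study the fully dynamic version, in which queries are interleaved with changes to $T$ and $P$. Throughout, $n$ bounds the lengths of both strings, $m=|P|$, $\sigma$ is the alphabet size, and $\mathrm{occ}$ is the number of occurrences.

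The static problem has efficient solutions for constant $k$. The errata trees of Cole et al. [10] use $O(n\log^k n)$ words and answer queries in $O(m+\log^k n\log\log n+\mathrm{occ})$ time. Smaller indexes were given by Chan et al. [4], Kociumaka and Radoszewski [13], and Bibbens et al. [3]. None of these indexes supports changes to the text. One edit alters every suffix that starts before it, and errata trees keep many copies of each suffix.

Another line of work deals with dynamic strings. Exact matching is possible with polylogarithmic update time [16, 1, 11], but errors have been much more expensive. We can search an exact index for every string close to $P$, which is efficient only for short patterns. Charalampopoulos et al. [7] answer a query on dynamic strings in $\tilde O(k^{O(1)}n/m)$ time, which is efficient only for long patterns; see [12] for recent progress on the dependence on $k$ in pattern matching with edits. The data structures of Clifford et al. [8] test one given text position per query. Very recently Naeini et al. [15] considered a dynamic pattern with $k$ wildcards in a dynamic text and obtained about $n^{k/(k+1)}$ time per operation. To our knowledge, no solution with sub-polynomial update and query time was known for $k$ mismatches, $k$ edits, or $k$ wildcards.

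| Ref. | Errors | Update | Decision query |
|---|---|---|---|
| [1] with enumeration | mismatches, edits | $\log^{O(1)}n$ | $\tilde O(m(\sigma m)^k)$ |
| [7] | mismatches, edits | $\log^{O(1)}n$ | $\tilde O(n/m)$ |
| [15] | wildcards | $\tilde O(n^{k/(k+1)})$ | $\tilde O(n^{k/(k+1)})$ |
| New, $n\log^{k+O(1)}n$ words | all three | $\log^{k+O(1)}n$ | $\log^{k+O(1)}n$ |
| New, $O(n)$ words, $\sigma=O(1)$ | all three | $\log^{O(k)}n$ | $\log^{O(k^2)}n$ |

*Table 1. Previous and new results for constant $k$. The new update bounds are amortized.*

We give such a solution for all three kinds of errors. Its update and query times are
$$2^{O(k)}\binom{\log n+k}{k}\log^{O(1)}n,$$
for every alphabet and every pattern length. This is polylogarithmic for constant $k$ and $n^{o(1)}$ for $k=o(\log n)$. Cohen-Addad et al. [9] showed that, under the Strong Exponential Time Hypothesis, even a static index with polynomial construction time cannot decide in $O(n^{1-\varepsilon})$ time when $k=\Theta(\log n)$. Our answers are always correct, and the time bounds hold with high probability (w.h.p.).

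Our index resembles the two-step scheme of Lewenstein, Nekrich and Vitter [14] for wildcard indexing. They build the expensive wildcard trees only for a sparse set of marked suffixes. A search among the marked suffixes identifies a small piece of the suffix tree, and a separate method finishes the search inside that piece. In [14] this saves space. In our index sparse marks also save update time: if each letter is visible from only a few marked positions, then an edit changes only a few entries of the expensive structure. The marks of [14] are chosen by lexicographic rank, which is not stable under edits. Our pieces are blocks of the text, and our marks are chosen by content.

Marks of this kind were used for dynamic exact matching [1] and for the dynamic longest common substring [5]. Marks near the violations of a period were used for mismatches in static strings [6, 13]. The index of Kociumaka and Radoszewski [13] for long patterns is the closest earlier work. It is static, it is limited to the Hamming distance, and it needs a separate structure for nearly periodic patterns. Our main technical result is a marking rule that covers both distances and all patterns, and that can be evaluated on a block in polylogarithmic time. The rule may miss occurrences, but it catches at least one in every block that has any. Its proof shifts an alignment along a period, an idea related to the structural results of [7].

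In Section 2 we recall results on dynamic strings. Section 3 describes the structure that stores the marked positions. In Sections 4 and 5 we define the marks. Section 6 contains the main result, and in Section 7 we reduce the space usage.

## 2 Preliminaries

We use the word RAM and an alphabet of size $n^{O(1)}$. We assume that $1\le k\le\log n$ and that the sequence of operations does not depend on our random choices. Let
$$\lambda=2^{O(k)}\binom{\lceil\log n\rceil+k}{k}.$$
In our bounds, $\tilde O(\cdot)$ hides a power of $\log n$ whose exponent does not depend on $k$.

The positions of a string $U$ are $0,\dots,|U|$, and the letter $U[x]$ lies between positions $x$ and $x+1$. We write $U[x..y)$, $U[..x)$ and $U[x..)$ for fragments, $\overline U$ for the reversal, and $\mathrm{lcp}$ for the length of the longest common prefix.

**Alignments.** The *moves* for the edit distance are $(1,1)$, $(1,0)$ and $(0,1)$. The only move for the Hamming distance is $(1,1)$. An *alignment* of $P$ in a string $B$ is a path of moves from a point $(0,a)$ to a point $(|P|,b)$, where $0\le a\le b\le |B|$. A step from $(x,y)$ to $(x+1,y+1)$ is a *match* if $P[x]=B[y]$. Every other step is an *error*, and the *cost* is the number of errors. Position $a$ is an *occurrence* with threshold $e$ if an alignment of cost at most $e$ starts at $(0,a)$. Along an alignment of cost at most $k$, the value $y-x$ varies by at most $k$.

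Let $\delta(X,S)$ be the least cost of an alignment of $X$ in $S$ that starts at $(0,0)$, or $\infty$ if there is none. An alignment of cost at most $e$ passes through $(x,y)$ if and only if
$$\delta\big(\overline{P[..x)},\overline{B[..y)}\big)+\delta\big(P[x..),B[y..)\big)\le e. \tag{1}$$
Removing a common prefix of $X$ and $S$ does not change $\delta(X,S)$. If $X$ is a prefix of $S$, then $\delta(X,S)=0$. Otherwise, for $\ell=\mathrm{lcp}(X,S)$,
$$\delta(X,S)=1+\min_{(\xi,\eta)}\delta\big(X[\ell+\xi..),\,S[\ell+\eta..)\big), \tag{2}$$
where the minimum is over the moves with $\ell+\eta\le|S|$. Hence $\min(\delta(X,S),k+1)$ can be computed with $O(3^k)$ lcp queries.

**Dynamic Strings.** We use the data structure of Gawrychowski et al., including the way it represents strings.

**Lemma 1** ([11]). *A collection of strings of total length $n^{O(1)}$ can be maintained with the following bounds, w.h.p. An explicit string $X$ is added in $O(|X|+\log n)$ time. A fragment of a stored string, or the concatenation of two stored strings, is added in $O(\log n)$ time. Two stored strings are compared lexicographically, and their lcp is found, in $O(\log n)$ time. Stored strings never change.*

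Every stored string has a *parse*, with $O(\log n)$ levels w.h.p. On each level the string is cut by *boundaries* into *phrases*, and each phrase carries a symbol. The phrases of level 0 are the letters. Level $h+1$ arises from level $h$ by erasing boundaries, and the symbol of a new phrase is determined by the symbols that were merged. The last level has one phrase. The parse has the following properties.

- **(a)** Phrases with equal symbols spell equal strings.
- **(b)** Whether a boundary of level $h$ is erased depends only on $h$ and on the symbols of the two adjacent phrases. The rule is the same for all strings in the collection.
- **(c)** For each $h$, this rule either erases exactly the boundaries between equal symbols, or never erases two consecutive boundaries.
- **(d)** The level-$h$ phrase containing a given letter can be found by descending the parse, in $O(\log n)$ time w.h.p.

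**Searching in a Short Text.** The second step of a query uses the following result.

**Lemma 2** ([7]). *Let $P$ and $B$ be stored as in Lemma 1, with $|B|=O(|P|)$. For either distance and any threshold $e\le k$, a representation of all occurrences of $P$ in $B$ by arithmetic progressions can be computed in $O(k^4\log^2 n)$ time w.h.p.*

## 3 Approximate Queries on a Set of String Pairs

A marked position will be represented by two strings, its left and right contexts. In this section we show how to evaluate condition (1) against many such pairs at once. The structure is an errata tree [10]. We follow the pivot-based presentation of Bibbens et al. [3] and adapt it to pairs of strings and to edits.

**Lemma 3.** *A set of labelled pairs $(S_1,S_2)$ of stored strings can be maintained under $N=n^{O(1)}$ insertions and deletions in $\tilde O(N\lambda)$ total time and space. Given stored strings $X_1,X_2$ and $e\le k$, we can find in $\tilde O(\lambda)$ time pointers to lists whose union consists of exactly the labels of the pairs with*
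$$\delta(X_1,S_1)+\delta(X_2,S_2)\le e.$$
*Each pair contributes to at most $3^k$ of these lists.*

*Proof.* We first describe a static structure. A node holds a nonempty set of items, each consisting of a label and $d\le2$ strings. It is built for some budget $e$ and serves all budgets up to $e$. If $d=0$, the node is just a list of labels.

Suppose that $d\ge1$. We write $S$ for the first string of an item. Let $M$ be the lexicographic median of these strings, and let $\ell_S=\mathrm{lcp}(S,M)$. The items with $S=M$ form the class $\mathcal S_0$. Let $\mu$ be a median of $\ell_S$ over the other items. They are divided into four classes:

- $\mathcal S_<$ contains the items with $\ell_S<\mu$, and $\mathcal S_>$ those with $\ell_S>\mu$;
- $\mathcal S_-$ and $\mathcal S_+$ contain the items with $\ell_S=\mu$ that are smaller and larger than $M$, respectively.

Each of these four classes has at most half of the items.

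Let $X$ be the first string of a query, and let $\ell=\mathrm{lcp}(X,M)$. For the class $\mathcal S_0$ we compute $\delta(X,M)$ by (2). If it is within the budget, we subtract it and continue in a child that holds $\mathcal S_0$ with the first strings dropped.

We *defer* to a child that holds a class unchanged in three situations:

- the class is $\mathcal S_<$ and $\ell<\mu$;
- the class is $\mathcal S_>$ and $\ell>\mu$;
- the class is $\mathcal S_-$ or $\mathcal S_+$, $\ell=\mu<|X|$, and $X$ lies on the same side of $M$ as the class.

At most one class is deferred. For each remaining class, one of the following cases holds for all its items, and we can tell which one from $\ell$, $\mu$, $|X|$ and the order of $X$ and $M$.

1. *$|X|=\ell\le\ell_S$.* Then $X$ is a prefix of $S$. We drop the first strings and keep the budget.
2. *$\ell_S<\ell$.* Then $\mathrm{lcp}(X,S)=\ell_S$. For each move $(\xi,\eta)$ we visit a child in which $S$ is replaced by $M[..\ell_S+\xi)\,S[\ell_S+\eta..)$. The query is unchanged.
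3. *$\ell<\ell_S$ and $\ell<|X|$.* Then $\mathrm{lcp}(X,S)=\ell$. For each move we visit a child that holds the class unchanged, and we replace $X$ by $M[..\ell+\eta)\,X[\ell+\xi..)$.
4. *$\ell=\ell_S=\mu<|X|$, and $X$ and $S$ lie on opposite sides of $M$.* Then $\mathrm{lcp}(X,S)=\mu$. For each move we visit a child in which $S$ is replaced by $S[\mu+\eta..)$, and we replace $X$ by $X[\mu+\xi..)$.

In cases 2–4 the budget decreases by one, and the class is abandoned if the budget was zero. The children for cases 2 and 4 omit the items with $\ell_S+\eta>|S|$. Those for case 2 also omit the items with $\ell_S=|M|$, to which this case never applies.

The contents of the children do not depend on the query. In cases 2–4, removing the inserted prefix of $M$, if any, from both strings leaves exactly the pair that appears in (2) for the move $(\xi,\eta)$. Correctness follows by induction. The search for a fixed item branches only when the budget decreases, and then into at most three children. So the item is returned at most $3^k$ times.

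Every step from a node to a child halves the number of items or decreases $d$. Thus the depth is $D=O(\log n)$. On any path, at most $k+2$ steps are not deferrals. From a node, an item or a query passes to at most one child by deferral and to at most 13 other children. Therefore it reaches at most
$$(D+1)\,13^{k+2}\binom{D+k+2}{k+2}=\tilde O(\lambda)$$
nodes. By Lemma 1 and linear-time selection, building a node takes $O(\log n)$ time per item. A query spends $O(3^k\log n)$ time in a node.

To delete a pair, we remove its label from its $\tilde O(\lambda)$ lists, using stored pointers. Pivots are left in place. Insertions are handled by the logarithmic method [2]: we keep $O(\log n)$ static structures whose sizes at construction are at most distinct powers of two, and merge them as in a binary counter. Each pair takes part in $O(\log n)$ constructions. ∎

## 4 Marked Positions Along a Period

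If both strings are periodic, an alignment can be shifted in many ways, and no small set of marks catches all of them. In this section we show that an alignment can be shifted until it runs into an irregularity of both strings at once.

Let $r$ be a position of a string $U$, and let $\rho\ge1$. An integer $t$ is a *break* of $(U,r,\rho)$ if the two fragments of length $\rho$ that end and start at $r+t\rho$ are different, or if one of them does not fit in $U$. If there is no break in $[t_1,t_2]$, then
$$U[r+(t_1-1)\rho\,..\,r+(t_2+1)\rho)\ \text{ lies in } U \text{ and has period } \rho. \tag{3}$$
The *rank* of a break $t$ is the number of breaks between $0$ and $t$, inclusive.

Let $c=3k+3$. The set $\mathrm{Per}(U,r,\rho)$ consists of all positions $r+t\rho+d$ of $U$ such that $|d|\le k$ and $t$ is within distance $c$ of a break of rank at most $8k+8$. It has $O(k^3)$ elements.

This set is easy to compute. If both fragments at $t$ fit in $U$, then the first break that is not smaller than $t$ is $t+\lfloor L/\rho\rfloor$, where $L=\mathrm{lcp}(U[r+(t-1)\rho..),U[r+t\rho..))$. The other direction is handled in $\overline U$. So $O(k)$ lcp queries suffice.

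**Lemma 4.** *Suppose that an alignment of $P$ in $B$ has cost at most $k$ and passes through $(x_0,y_0)$. Let $y^*=y_0+q\rho$ be a position of $B$ such that $(B,y_0,\rho)$ has no break strictly between $0$ and $q$. Then an alignment of the same cost passes through a point of $\mathrm{Per}(P,x_0,\rho)\times\mathrm{Per}(B,y^*,\rho)$.*

*Proof.* We translate the coordinates so that $x_0=y_0=0$, and take all breaks and ranks relative to these positions. Replacing $y_0$ by $y^*$ increases the rank of a break by at most one. So we may use all breaks of rank at most $8k+7$.

Let $I=[t^-,t^+]$ be the set of integers $t$ such that $t\rho$ is a position of $P$. Then $0\in I$, and both $t^-$ and $t^+$ are breaks of $P$. From now on, a break of $P$ means a break in $I$.

An alignment *has shift $j$* if $|y-x+j\rho|\le k$ at all its points. The given alignment has shift 0. A *contact at shift $j$* is a pair $(t,u)$ of a break of $P$ and a break of $B$ with $|t-j-u|\le c$.

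It suffices to find, for some $j$, an alignment of the same cost with shift $j$ and a contact at shift $j$ whose two breaks have rank at most $8k+7$. Indeed, this alignment contains a point $(t\rho,(t-j)\rho+d)$ with $|d|\le k$, and both coordinates belong to the required sets.

Call a break *lonely* if it is in no contact at shift 0.

*Claim 1. $P$ has at most $2k+2$ lonely breaks, and $B$ has at most $2k$ lonely breaks in $I$.*

Let $t\notin\{t^-,t^+\}$ be a lonely break of $P$. Consider the subpath of the given alignment from its last point with $x=(t-1)\rho$ to its first point with $x=(t+1)\rho$. Since $B$ has no break in $[t-c,t+c]$, by (3) this subpath stays in a fragment of $B$ with period $\rho$. If it had no error, then $t$ would not be a break. Each error lies on at most two of these subpaths, which proves the first bound.

Let $u\in I$ be a lonely break of $B$. Then $[u-c,u+c]$ lies inside $I$ and contains no break of $P$. By (3) and $c\ge k$, the alignment crosses the whole range from $y=(u-1)\rho$ to $y=(u+1)\rho$, and it does so inside a fragment of $P$ with period $\rho$. The same argument applies with the strings exchanged.

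*Claim 2. If an alignment of cost at most $k$ has shift $j$ and there is no contact at shift $j$, then an alignment of the same cost has shift $j+1$.*

By translating the coordinates of $B$ we may assume that $j=0$. List the breaks of both strings that lie in $I$ in increasing order. The first and last ones are $t^-$ and $t^+$.

Suppose that two neighbors $v<v'$ in this list belong to different strings. Then $v'-v>c$, so $[v+k+2,\,v'-k-2]$ contains at least $k+1$ integers. For one such integer $t$, the alignment passes from $x=(t-1)\rho$ to $x=t\rho$ by $\rho$ consecutive matches. We cut the alignment at the end of these matches.

The cuts divide the alignment into parts, each associated with breaks of one string only. The first and last parts are associated with $P$. We replace every part, running from $(x,y)$ to $(x',y')$, by a path of the same cost from $(x,y-\rho)$ to $(x',y'-\rho)$.

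- *The part is associated with $P$.* Let $t$ and $t'$ be the indices of its two cuts, where we take $t=t^-$ for the first part and $t'=t^+$ for the last. Then $B$ has no break in $[t-k-1,t'+k+1]$. By (3), $B[y-\rho..y')$ lies in $B$ and has period $\rho$. We translate the part by $(0,-\rho)$, and every step compares the same letters as before.

- *The part is associated with $B$.* By (3), $P[x-\rho..x')$ has period $\rho$. We remove the last $\rho$ steps of the part, which are matches, and translate the rest by $(\rho,0)$. This gives a path of the same cost from $(x+\rho,y)$ to $(x',y'-\rho)$. The $\rho$ steps preceding the part are matches too, so $B[y-\rho..y)=P[x-\rho..x)=P[x..x+\rho)$. Hence we can join $(x,y-\rho)$ to $(x+\rho,y)$ by $\rho$ matches.

The new parts form an alignment. Every value of $y-x$ on it is an old value minus $\rho$, and no new kind of move is used. This proves Claim 2.

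Suppose first that there is a contact at shift 0. Choose one, $(t,u)$, with the smallest $|t|$. The two signs of $t$ are symmetric, so let $t\ge0$. The breaks of $P$ in $[0,t)$ are lonely, so $t$ has rank at most $2k+3$. The breaks of $B$ in $[0,t-c)$ are also lonely, because a contact with one of them would involve a break $t'$ with $|t'|<t$. Since $|u-t|\le c$, the rank of $u$ is at most $2k+2c+1=8k+7$.

Now suppose that there is no contact at shift 0. By Claim 1, $P$ has at most $2k+2$ breaks and $B$ has at most $2k$ breaks in $I$. All sufficiently small integers are breaks of $B$. So there is a least $j\ge1$ with a contact $(t,u)$ at shift $j$, and by Claim 2 an alignment of the same cost has shift $j$.

It remains to bound the rank of $u$. We have $t^--j-c\le u\le t^++c$. By the choice of $j$, the string $B$ has no break in $[t^--j-c+1,\,t^-]$ or in $[t^+,\,t^++c]$. Thus $u$ is either in $I$ or the nearest break to the left of $I$. Its rank is at most $2k+1$. ∎

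## 5 Marked Positions in Arbitrary Strings

Fix a scale $s$ and a stored string $U$ with $|U|\le16s$. We define a set $\mathrm{Mark}_s(U)$ of positions. If $s<8k$, all positions are marked. Otherwise let $g=\lfloor s/(8k)\rfloor$, and call the multiples of $g$ *grid positions*. There are $O(k)$ of them in $U$. For every grid position $z$ and every level $h$ of the parse of $U$, we mark:

- **(i)** the $h+2$ nearest level-$h$ boundaries to the left of $z$ and the $h+2$ nearest to the right of $z$, or all of them if there are fewer;
- **(ii)** the set $\mathrm{Per}(U,r,\rho)$, where $U[r..r+\rho)$ is the level-$h$ phrase containing the letter $U[z]$, if this letter exists.

By property (d) and Section 4, the set $\mathrm{Mark}_s(U)$ has size $\tilde O(1)$ and is computed in $\tilde O(1)$ time.

**Lemma 5.** *Let $P$ and $B$ be stored in the same collection, with $s\le|P|<2s$ and $|B|\le16s$. If $P$ has an alignment in $B$ of cost at most $k$, then an alignment of the same cost passes through a point of $\mathrm{Mark}_s(P)\times\mathrm{Mark}_s(B)$.*

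*Proof.* The statement is obvious for $s<8k$. Otherwise the alignment contains at least $(s-k)/(k+1)\ge3g$ consecutive matches. So it matches a copy of some string $X$ of length $3g$ in $P$ with a copy of $X$ in $B$. We measure positions from the start of $X$. The grids of the two strings may differ, but each has a position in every interval of $g$ consecutive positions.

We define sets $C_0\supseteq C_1\supseteq\cdots$ of positions in $X$. As long as $C_h$ is nonempty, it satisfies three conditions.

1. In both copies, the elements of $C_h$ are consecutive boundaries of level $h$.
2. The phrases between them carry the same symbols in both copies.
3. In each copy, at most $h$ other level-$h$ boundaries lie strictly inside $X$ on either side of $C_h$.

We start with $C_0=\{1,\dots,3g-1\}$. Call an element of $C_h$ *inner* if it is neither the smallest nor the largest. By property (b), an inner element is erased in both copies or in neither. Let $C_{h+1}$ consist of the inner elements that are not erased. The first two conditions are preserved. So is the third, since only one more boundary is given up on each side.

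Let $C_h$ be the last nonempty set, and let $\alpha$ and $\beta$ be its smallest and largest elements. We distinguish four cases.

If $\alpha\ge g$, each copy has a grid position in $[0,g)$. Then $\alpha$ is one of the first $h+1$ level-$h$ boundaries after it, so $\alpha$ is marked in both strings by (i).

If $\beta\le2g$, then $\beta$ is marked in both strings by the symmetric argument.

If $\alpha<g$, $\beta>2g$ and $|C_h|\le3$, each copy has a grid position in $[g,2g)$. Then $\beta$ is one of the first two level-$h$ boundaries after it, and again it is marked in both strings. In these three cases the given alignment passes through a pair of marks.

Finally, let $\alpha<g$, $\beta>2g$ and $|C_h|\ge4$. All inner elements of $C_h$ are erased, and two of them are consecutive. By properties (c) and (a), all level-$h$ phrases between $\alpha$ and $\beta$ spell the same string. Let $\rho$ be its length.

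Each of the two strings has a grid position in $[g,2g)$, and the letter at this position lies in one of these phrases. Let that phrase start at position $x_0$ of $P$ and at position $y^*$ of $B$, respectively. Let $y_0$ be the position of $B$ that corresponds to $x_0$ in the other copy of $X$. Then $y^*-y_0$ is a multiple of $\rho$. There is no break strictly between $y_0$ and $y^*$, since every boundary there separates two equal phrases. The sets $\mathrm{Per}(P,x_0,\rho)$ and $\mathrm{Per}(B,y^*,\rho)$ are marked by (ii), and Lemma 4 completes the proof. ∎

## 6 Approximate Pattern Queries on a Dynamic Text

We can now describe the index. An *update* inserts, deletes or replaces a letter of $T$ or $P$, or moves a fragment to another place in the same string.

**Data Structure.** For every power of two $s\le n$ we divide $T$ into *chunks* with lengths in $[4s,8s]$. A text shorter than $4s$ is a single chunk. The chunks of one scale are kept in a balanced tree with their lengths, so we can convert between chunks and text positions in $O(\log n)$ time.

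A *block* is the union of two consecutive chunks, or the whole text if there is only one chunk. A block has at most $16s$ letters. Every fragment of length at most $4s$ lies in a block, and every letter lies in at most two blocks of scale $s$.

For each scale we keep a structure $D_s$ of Lemma 3. For every block $B$ of scale $s$ and every $y\in\mathrm{Mark}_s(B)$, it contains the pair
$$\big(\overline{B[..y)},\ B[y..)\big),$$
labelled with a pointer to the block. There are $O(n)$ blocks over all scales, so the construction takes $\tilde O(n\lambda)$ time and space.

We use two independent collections of Lemma 1. The first holds $T$, $P$ and the blocks, and its parses define the marks. The second holds these strings, their reversals, and all strings derived from them, and it answers the lcp queries. In this way the operations applied to each collection are independent of its own random bits.

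**Updates.** The new text or pattern, and its reversal, are formed by $O(1)$ operations of Lemma 1. An update of the pattern needs nothing more.

An update of the text cuts it at $O(1)$ places. On each scale we rearrange the chunks by $O(1)$ operations on the balanced tree. Around each cut we then redivide $O(1)$ neighboring chunks. This is possible because any string of length at least $4s$ can be divided into chunks of admissible length.

Thus $O(1)$ blocks per scale disappear and $O(1)$ new ones appear. We delete the pairs of the former from $D_s$. For the latter we compute the marks and insert the pairs. All other pairs remain valid, because they depend only on the contents of their blocks.

An update therefore causes $\tilde O(1)$ operations of Lemma 3 and takes $\tilde O(\lambda)$ amortized time. We rebuild everything after every $n$ updates. This keeps the space at $\tilde O(n\lambda)$ and the total length of the stored strings at $n^{O(1)}$.

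**Queries.** Let $e\le k$ be the threshold of the query. If $m\le e$, the answer depends only on $m$ and $|T|$. Otherwise choose the scale with $s\le m<2s$. A fragment of $T$ within distance $e$ of $P$ is nonempty and shorter than $4s$, so it lies in a block of scale $s$.

In the first step we compute $\mathrm{Mark}_s(P)$. For each of its elements $x$ we query $D_s$ with the strings $\overline{P[..x)}$ and $P[x..)$ and with budget $e$. By (1), every block in the returned lists contains an occurrence. By Lemma 5, every block that contains an occurrence is in some returned list. Hence $P$ occurs in $T$ if and only if one of the lists is nonempty. This is decided in $\tilde O(\lambda)$ time.

In the second step we read the lists and remove repeated blocks. At most $2\,\mathrm{occ}$ distinct blocks are returned. Each of them appears $\tilde O(3^k)$ times, because it and $P$ have $\tilde O(1)$ marks. We apply Lemma 2 to each of these blocks, translate the answers into text positions, and remove duplicates. The strings created by a query are discarded by undoing its changes to the collections.

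**Theorem 6.** *Let $1\le k\le\log n$. For the Hamming distance and for the edit distance, there is a data structure of size $\tilde O(n\lambda)$, built in $\tilde O(n\lambda)$ time, that supports updates of the text and of the pattern in $\tilde O(\lambda)$ amortized time. For any threshold $e\le k$, it decides whether the pattern occurs in the text in $\tilde O(\lambda)$ time and reports all occurrences in $\tilde O(\lambda+3^k\,\mathrm{occ})$ time. The answers are always correct, and the bounds hold w.h.p.*

By Lemma 1, a query can also supply a new pattern explicitly, at an additional cost of $O(m)$. If the pattern is specified as a fragment of $T$, the bounds do not change.

Wildcards in the pattern are a special case. We represent a wildcard by a letter that never appears in the text, and add the number of wildcards to the Hamming threshold. Moreover, $\lambda=O(\log^k n)$ for constant $k$. For $k=o(\log n)$ we have $\lambda\le2^{O(k)}(1+\lceil\log n\rceil/k)^k=n^{o(1)}$. We obtain our first main result.

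**Corollary 7.** *Fully dynamic pattern matching with $k$ mismatches, $k$ edits, or $k$ wildcards in the pattern can be solved with amortized update time and decision time $\log^{k+O(1)}n$ for constant $k$. Both times are $n^{o(1)}$ for $k=o(\log n)$.*

## 7 Approximate Pattern Queries in Less Space

In this section $k$ and $\sigma$ are constants. As in [14], we make the marked positions so sparse that their errata trees fit into the space budget.

**Long Patterns.** Let $\tau=\log^{k+O(1)}n$ be a power of two that is at least the cost of processing one block, and at least the amortized cost of one update, in Section 6. We keep only the scales $s\ge\tau$. They have $O(n/\tau+\log n)$ blocks in total, so they are built in $O(n)$ time and space. Storing $T$, $P$ and their reversals takes $O(n)$ words by Lemma 1.

We now rebuild after every $n/\tau$ updates. These updates allocate $O(n)$ words, and the rebuilding adds $O(\tau)$ amortized time per update. Patterns with $m\ge\tau$ are handled as before. The temporary strings of Lemma 2 are discarded after each block.

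**Short Patterns.** We keep the letters of $T$ in a balanced tree in text order. A second balanced tree has one node for each letter, and the key of this node is the string of at most $2\tau$ letters starting there. Keys are not stored, but are read from the first tree when needed. Both trees take $O(n)$ words. An update changes $O(\tau)$ keys. We remove their nodes before the update and insert them again afterwards, in $\tilde O(\tau^2)$ time.

For a pattern with $m<\tau$ we generate the $O(\tau^k)$ strings over the text alphabet that are within the given distance of $P$. Each has length at most $2\tau$. The keys that begin with such a string form an interval of the second tree, which we find in $\tilde O(\tau)$ time. The occurrences of $P$ are the text positions of the nodes in these intervals.

**Theorem 8.** *If $k$ and $\sigma$ are constants, there is a data structure of $O(n)$ words for fully dynamic pattern matching with $k$ mismatches, $k$ edits, or $k$ wildcards in the pattern. It supports updates in $\log^{O(k)}n$ amortized time, decides whether the pattern occurs in $\log^{O(k^2)}n$ time, and reports all occurrences in $(1+\mathrm{occ})\log^{O(k^2)}n$ time. The bounds hold w.h.p.*

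We have not tried to optimize the additive constant in the exponent of Corollary 7. We do not know whether polylogarithmic bounds are possible in linear space for large alphabets.

## References

1. S. Alstrup, G. S. Brodal, and T. Rauhe. Pattern matching in dynamic texts. *SODA*, 2000.
2. J. L. Bentley and J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms*, 1980.
3. J. Bibbens, L. Borevitz, and S. McCauley. Space-efficient text indexing with mismatches using function inversion. arXiv:2604.01307, 2026.
4. H.-L. Chan, T.-W. Lam, W.-K. Sung, S.-L. Tam, and S.-S. Wong. A linear size index for approximate pattern matching. *J. Discrete Algorithms*, 2011.
5. P. Charalampopoulos, P. Gawrychowski, and K. Pokorski. Dynamic longest common substring in polylogarithmic time. *ICALP*, 2020.
6. P. Charalampopoulos, T. Kociumaka, S. P. Pissis, and J. Radoszewski. Faster algorithms for longest common substring. *ESA*, 2021.
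7. P. Charalampopoulos, T. Kociumaka, and P. Wellnitz. Faster approximate pattern matching: A unified approach. *FOCS*, 2020.
8. R. Clifford, P. Gawrychowski, T. Kociumaka, D. P. Martin, and P. Uznański. The dynamic $k$-mismatch problem. *CPM*, 2022.
9. V. Cohen-Addad, L. Feuilloley, and T. Starikovskaya. Lower bounds for text indexing with mismatches and differences. *SODA*, 2019.
10. R. Cole, L.-A. Gottlieb, and M. Lewenstein. Dictionary matching and indexing with errors and don't cares. *STOC*, 2004.
11. P. Gawrychowski, A. Karczmarz, T. Kociumaka, J. Łącki, and P. Sankowski. Optimal dynamic strings. *SODA*, 2018.
12. T. Kociumaka. Pattern matching with edits in $\tilde O(n+k^3\cdot n/m)$ time. arXiv:2611.37493, 2026.
13. T. Kociumaka and J. Radoszewski. Space-efficient $k$-mismatch text indexes. *SODA*, 2026. arXiv:2510.26264.
14. M. Lewenstein, Y. Nekrich, and J. S. Vitter. Space-efficient string indexing for wildcard pattern matching. *STACS*, 2014.
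15. A. Ataee Naeini, A.-P. Mobed, M. Seddighin, and S. Seddighin. Dynamic pattern matching with wildcards. arXiv:2601.16182, 2026.
16. S. C. Sahinalp and U. Vishkin. Efficient approximate and dynamic matching of patterns using a labeling paradigm. *FOCS*, 1996.
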